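\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\def\proof{\par\noindent{\bf Proof.\ }}
\def\eop{\hfill$\square$\vskip 3mm}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\bC{\mathbf C}
\def\cW{\mathcal W}
\def\sX{\mathsf X}
\def\sY{\mathsf Y}
\def\eps{\varepsilon}

\begin{document}
\title{Random triangulations of bounded degree\\ converge to the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every sufficiently large $D$ a uniform triangulation of the
sphere with $N$ faces and all vertex degrees at most $D$, with distances divided
by $N^{1/4}$, converges to the Brownian sphere. The proof uses a vertex splitting
that replaces the degree constraint by nonnegative weights on triangulations with
multiple holes.
\end{abstract}

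\section{Introduction}
\subsection{Definitions}
A \emph{triangulation} is a planar map whose faces all have degree $3$.
As in~\cite{K07}, loops and multiple edges are allowed; a loop contributes $2$ to
the degree of its vertex. The \emph{size} $|T|$ is the number of triangles, and is
even. A map is \emph{rooted} if it has a distinguished oriented edge, whose origin
is denoted by $\rho$, and \emph{pointed} if it has a distinguished vertex.
Unrooted objects are counted with the factor $1/|\mathrm{Aut}|$.
We write $d_G$ for the graph distance on the vertices of $G$, and $B(X)$ for a set
of vertices $X$ together with its neighbours.

The \emph{Brownian sphere} is the random compact metric space that arises as the
scaling limit of uniform triangulations and quadrangulations~\cite{LG,Mi}.
It is homeomorphic to $S^2$~\cite{LGP}, and its volume measure has full support.

The letters $c,C$ denote positive constants that may change from line to line.
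The symbols $O_P,o_P$ denote estimates in probability, and ``w.h.p.'' means with
probability tending to one.

\subsection{Main result}
\begin{theorem}\label{T1}
There is $D_0$ such that the following holds for every $D\ge D_0$. Let $U_N$ be
uniform among the rooted triangulations with $N$ triangles and all vertex degrees
at most $D$. Then, for some constant $c_D>0$, the metric space
\[ \big(U_N,\ c_D\,N^{-1/4}\,d_{U_N}\big) \]
converges in distribution to the Brownian sphere in the Gromov--Hausdorff
topology, as $N\to\infty$ through even values.
\end{theorem}

The degree of a vertex measures its curvature, so the theorem says that a fixed
bound on the curvature does not change the continuum limit of two-dimensional
quantum gravity. We do not compute $D_0$, and the method does not reach small
values such as $D=7$. For $D=6$ the class is of a different nature, since it grows
only polynomially~\cite{Th}.

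The obstacle is one of signs. Inclusion--exclusion over the vertices of degree
above $D$ leads to a model in which triangulations with several holes are inserted
with signed weights. This suffices for counting, but it gives no probability space
on which to measure distances. Nonnegative weights of this kind cannot forbid any
degree, because the term with no insertion is always present. We therefore
represent $U_N$ as the image of an \emph{unconstrained} triangulation whose large
vertices are split into trees. The weight that makes the image exactly uniform
turns out to have a nonnegative expansion (Proposition~\ref{P2}).

\subsection{Related work}
Triangulations with multiple holes were enumerated by Krikun~\cite{K07}, and
bijectively by Bernardi and Fusy~\cite{BF}. Convergence to the Brownian sphere is
known for maps weighted by their face degrees~\cite{LG,AA}, and we use this
result. Constraining the vertex degrees as well is much harder.
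Bernardi~\cite{Be} counted triangulations with small lower bounds on the degrees.
Kazakov, Staudacher and Wynter~\cite{KSW} found, by methods of theoretical
physics, that a special family of curvature weights leaves the critical behaviour
unchanged.

Gluing surfaces with several boundaries into the faces of maps gives the stuffed
maps of Borot~\cite{Bo}. The stability of their critical point under small weights
was predicted from matrix models~\cite{Ko}. The decomposition of
Section~\ref{sec.patch} is close to the one used for percolation in~\cite{BCM},
and the exploration of Section~\ref{sec.peel} is Budd's peeling~\cite{Bu}.

The idea of comparing two local metrics on a random map by subadditivity is due to
Curien and Le Gall~\cite{CLG}; see also~\cite{Le,AFL}. These works rely on
Krikun's skeleton decomposition~\cite{K03} of uniform triangulations or
quadrangulations. Our maps have faces of all degrees, and we work instead with the
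slices of Bouttier and Guitter~\cite{BG}.

\subsection{Plan of the paper}
Section~\ref{sec.rel} derives and solves the equations for triangulations with
weighted patches. Section~\ref{sec.split} reduces the bounded degree model to this
setting, with nonnegative weights. Section~\ref{sec.dist} compares its metric with
that of a Boltzmann map, the size being random. The size is fixed in
Section~\ref{sec.proof}, which completes the proof.

\section{Recurrence relations}\label{sec.rel}
\subsection{Triangulations with patches}\label{sec.patch}
Let $X$ be a nonempty connected set of vertices of $T$. Its \emph{patch} $P(X)$
consists of the triangles incident to $X$, glued only along the edges incident to
$X$, with the vertices of $X$ marked. It is a triangulated sphere with holes, whose
lengths $p_1,p_2,\dots$ satisfy $\sum p_i\le|P|$. An \emph{activity} is a complex
function $z$ on patches. To a pair $(T,A)$, where $A$ is any set of vertices, we
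give the weight
\begin{equation}\label{weight}
x^{|T|}\prod_{X\text{ component of }A} z(P(X)).
\end{equation}
Let $Z(x)$ be the total weight of rooted pairs.

The components of $T\setminus A$ that have an edge are called \emph{gaskets}.
Each face of a gasket has a \emph{filling}. This is either one triangle, or a patch
glued along one of its holes, the other holes being closed by further gaskets with
filled faces. Let $q_p$ be the total weight of the fillings of a face of degree
$p$. Let $W_p$ count rooted planar maps with root face of degree $p$, with weight
$q_k$ for every other face of degree $k$, and put $W_0=1$. Then
\begin{align}
q_p&=\Phi_p(x,W):=x\,1_{p=3}+\sum_{P:\,p_1=p}z(P)x^{|P|}\prod_{i\ge2}W_{p_i},
\label{Phi}\\
Z&=\Psi(x,W):=W_2-1+\sum_{P}z(P)x^{|P|}\prod_{i\ge1}W_{p_i}.\label{Psi}
\end{align}
In \eqref{Phi} the patch is rooted on its first hole. In \eqref{Psi} it is rooted
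at an edge incident to a marked vertex, and $W_2-1$ accounts for a root lying in a
gasket.

We use the classical solution for planar maps~\cite{BG,Bou,Ey}.
Put $y=\xi+S+R/\xi$, where
\begin{equation}\label{RS}
R=1+\sum_k q_k[\xi^{-1}]y^{k-1},\qquad S=\sum_kq_k[\xi^0]y^{k-1}.
\end{equation}
The pointed version of $W_p$ and the derivatives of $W_p$ are
\begin{equation}\label{cyl}
W_p^\bullet=[\xi^0]y^p,\qquad
\bC_{pk}:=\frac{\partial W_p}{\partial q_k}
=\frac1k\sum_{j\ge1}j\,[\xi^j]y^p\,[\xi^{-j}]y^k .
\end{equation}
By Euler's formula it follows that
\begin{equation}\label{W}
W_p=\frac2{p+2}\Big(W_p^\bullet-\sum_k\big(\tfrac k2-1\big)q_k\bC_{pk}\Big).
\end{equation}
For $z=0$ we get $R=1+2xRS$ and $S=x(S^2+2R)$, so $8x^2=R^{-1}-R^{-3}$.
The singularity is at $x_c=(12\sqrt3)^{-1/2}$, where $R=\sqrt3$.
We put $b=S+2\sqrt R$, and write $b_c,W_p^c$ for the values at $z=0$, $x=x_c$.

\subsection{A peeling estimate}\label{sec.peel}
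The \emph{tiles} of $(T,A)$ are the patches of the components of $A$ and the
remaining triangles. A set $X$ of vertices is \emph{linked} if it is connected for
the relation of lying on a common tile. Let $m(X)$ be three times the number of
triangles in the tiles incident to $X$, that is, their number of corners.

\begin{lemma}\label{peel}
Let $z\ge0$, $x\ge x_c/2$ and $\theta>0$. Suppose that $R,S$ converge, that
$b\le2b_c$, and that
$\sum_Pz(P)(xe^\theta)^{|P|}b^{p_1}\prod_{i\ge2}W_{p_i}\le1$, the patches being
rooted as in \eqref{Phi}. Then $W_p^{1/p}\to b$. If $(T,A)$ is rooted in a gasket
and drawn according to \eqref{weight}, then
\[ \E\sum_{X\ni\rho\text{ linked},\ |X|=k}e^{\delta m(X)}\le C^k\qquad(k\ge1), \]
where $\delta,C>0$ depend only on $\theta$.
\end{lemma}
\proof
Give a weight $u\in[0,1]$ to each undistinguished vertex in $W_p^\bullet$. This
replaces $R,S$ by series $R_u,S_u$ that increase to $R,S$. Integrating in $u$ shows
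that $W_p$ is the $p$-th moment of $S_u+2\sqrt{R_u}\cos\varphi$, with $u$ and
$\varphi$ uniform. Hence $W_{p+j}\le b^jW_p$ for even $p$ and $j\ge0$. Tutte's
equation gives $W_p\ge xW_{p+1}\ge xW_{p-1}$. Therefore $W_p^{1/p}\to b$, and
\begin{equation}\label{ratio}
W_{p+j}\le Cb^jW_p\qquad(p\ge1,\ j\ge-1).
\end{equation}

Open the root edge into a hole of length $2$ and explore $(T,A)$ step by step.
A step picks an edge of a hole, of length $p$ say. Either it glues this edge to
another edge of the same hole, or it reveals the tile behind it. The unexplored
holes are filled independently, with partition functions $W_p$. So a given patch
$P$ is revealed with probability
$z(P)x^{|P|}\prod_{i\ge2}W_{p_i}\cdot W_{p+p_1-2}/W_p$. By \eqref{ratio} the size
of the revealed tile has a uniform exponential tail.

A vertex of the explored surface has at most one corner in a hole. To \emph{close}
the vertex, we repeatedly pick the edge following this corner, until the corner
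disappears. For $p\ge2$ this happens in one step with probability at least
$W_{p-2}/W_p\ge c$. For $p=1$ we pass to $p=2$ with probability at least $c$.
Thus the number of corners revealed while closing a vertex has a bounded
exponential moment of some order $3\delta$, conditionally on the past.

Number the corners as they are revealed. Given $X$, close $\rho$, and then
repeatedly close the untreated vertex of $X$ that has the corner of smallest
number. This reveals exactly the tiles incident to $X$. The set $X$ is determined
by $(T,A)$ and by the increasing sequence of the $k-1$ numbers used. For a fixed
sequence, the corresponding exploration reveals $m$ corners with probability at
most $C^ke^{-3\delta m}$. So the expectation is at most
$\sum_m\binom m{k-1}C^ke^{-2\delta m}$, and
$\binom m{k-1}\le e^{\delta m}\delta^{1-k}$ finishes the proof.
\eop

Write $\E_c$ for the case $z=0$, $x=x_c$, in which linked means connected.
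There is an absolute constant $\theta\in(0,\delta/2]$, fixed from now on, such that
\begin{equation}\label{ball}
\E_c\sum_{X\ni\rho\text{ connected},\ |X|=k}e^{2\theta m(B(X))}\le C^k.
\end{equation}
Indeed, take $2\theta=\delta/r$ with $r$ large. The terms with
$m(B(X))\le r\,m(X)$ are covered by the lemma. In the other terms $Y=B(X)$
satisfies $m(Y)>r|Y|$, and $Y$ arises from at most $2^{|Y|}$ sets $X$. These terms
contribute at most $\sum_j(2Ce^{-\delta r/2})^j\le1$.

\subsection{Solution of the equations}
We measure activities by
\[ \|z\|=\E_c\sum_{X\ni\rho\text{ connected}}|z(P(X))|\,e^{\theta m(X)}. \]
Up to a constant factor this is
$\sum_P|z(P)|(x_ce^{3\theta})^{|P|}\prod_iW^c_{p_i}$, summed over patches rooted at
a corner of a marked vertex. Fix $b_c<b_0<b_1<b_c\min(2,e^{\theta/2})$. For the
sequences $q$ and $W$ we use the Banach norms
$\|q\|=\sum|q_k|b_1^k$ and $\|W\|=\sup|W_p|b_1^{-p}$. Subscripts $x,W$ on $\Phi$
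and $\Psi$ denote partial derivatives.

\begin{proposition}\label{P1}
If $\|z\|$ is small enough, there is $x_*=x_c+O(\|z\|)$, analytic in $z$, with the
following properties, uniformly in $z$.
\begin{itemize}
\item[(a)] The series $R,S,q,W,Z$ are analytic in a fixed disc of radius larger
than $x_c$, cut radially outwards from $\pm x_*$. There
$|S|+2\sqrt{|R|}\le b_0$, $\|\bC\|\le1$ and $\|\Phi_W\|=O(\|z\|)$.
\item[(b)] Near $x_*$ the functions $R,S,q',W',Z'$ are analytic in
$\sqrt{x_*-x}$. The linear term is nonzero for $S$, $2R+S^2$, $W_1'$ and $Z'$.
\item[(c)] At $x_*$, the Jacobian in $(R,S)$ of the right-hand sides of
\eqref{RS} has spectral radius $1$.
\end{itemize}
If moreover $z\ge0$, then Lemma~\ref{peel} applies at $x=x_*$.
\end{proposition}
\proof
By Lemma~\ref{peel}, $b_1^p\le CW_p^ce^{\theta p/2}$. So, for some $\eps_0>0$,
every $W$ within distance $\eps_0$ of the set $\{|W_p|\le W_p^c\ \forall p\}$
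satisfies $|W_p|\le W_p^ce^{\theta p}$. For such $W$ and $|x|<x_ce^\theta$, the
sums over patches in \eqref{Phi} and \eqref{Psi} are analytic and of norm
$O(\|z\|)$, even with an extra factor $e^{\theta|P|}$. By Cauchy's estimates their
derivatives are also $O(\|z\|)$ on a slightly smaller domain.

Let $\Gamma$ be the compact set of the triples $(x,R(x),S(x))$, $|x|\le x_c$, for
$z=0$. Near $\Gamma$ we have $|W_p^\bullet|\le b_0^p$ and
$|\bC_{pk}|\le b_0^{p+k}$. Hence \eqref{W} defines $W$ as an analytic function of
independent variables $q,R,S$. Substitute it in \eqref{Phi}. For $(x,R,S)$ in a
fixed neighbourhood of $\Gamma$, the contraction principle gives an analytic
solution $q=(x1_{p=3})_p+O(\|z\|)$. Now \eqref{RS} is a system of two equations in
$(x,R,S)$, which differs by $O(\|z\|)$ from the system for $z=0$.

For $z=0$ the determinant of this system in $(R,S)$ is $(3-R^2)/(2R^2)$. On
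$\Gamma$ it vanishes only at $\pm x_c$. Away from these points the implicit
function theorem gives a unique nearby solution, which also extends slightly beyond
$|x|=x_c$. Its Taylor series at $0$ is the unique formal solution. At $x_c$ the
determinant in $(x,S)$ is $2RS(2xS-1)-2xR(S^2+2R)<0$. So the solution curve is
parametrized by $R$, and $x(R)$ has a nondegenerate critical point. Both facts
persist under the perturbation, and we let $x_*$ be the critical value. The local
solutions agree on overlaps by uniqueness, and $-x_*$ is handled by parity. This
proves (a), and shows that $R,S$ are analytic in $\sqrt{x_*-x}$.

The identities $W'=\bC q'$ and $q'=\Phi_x+\Phi_WW'$ extend by analytic
continuation. They give
\begin{equation}\label{chain}
W'=\sum_{j\ge0}(\bC\Phi_W)^j\bC\Phi_x,\qquad Z'=\Psi_x+\Psi_WW'.
\end{equation}
So $q',W',Z'$ are analytic functions of $(x,R,S)$. For $z=0$ we have $dS/dR>0$ at
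$x_c$, while $W_1'=R^2+RS^2$ and $Z'=4R^2S+2RS^3$. The linear terms in (b) are
therefore nonzero for $z=0$, and hence for small $z$.

Finally, at $x_*$ we have $dq/dR=q'\,dx/dR=0$. Differentiating \eqref{RS} along the
curve shows that the Jacobian has the eigenvalue $1$. The other eigenvalue is close
to its value $1-2/\sqrt3$ for $z=0$. The last assertion follows from the first
paragraph, since $b\le b_0$.
\eop

The transfer theorem~\cite{FS} now gives $[x^n]Z\sim\kappa\,n^{-5/2}x_*^{-n}$ for
even $n$, with $\kappa\ne0$. It also gives, uniformly in $z$,
\begin{equation}\label{coef}
\big|x_*^n[x^n]\bC_{pk}\big|\le\frac{Cb_0^{p+k}}{(n+1)^{3/2}},\qquad
\big\|x_*^n[x^n]\Phi_W\big\|\le\frac{C\|z\|}{(n+1)^{5/2}},
\end{equation}
because $W$ has no term in $\sqrt{x_*-x}$. The second bound holds without the
factor $\|z\|$ for $\Phi_x,\Psi_x,\Psi_W$.

\section{Removing the degree constraint}\label{sec.split}
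Let $t_N$ be the number of triangulations in Theorem~\ref{T1}. Take
$z(P(X))=(-1)^{|X|}$ if all vertices of $X$ have degree above $D$, and $0$
otherwise. Then $Z=\sum t_Nx^N$. Since $m(X)\ge D|X|$ whenever $z\neq0$,
Lemma~\ref{peel} shows that $\|z\|\to0$ as $D\to\infty$. So for large $D$
\begin{equation}\label{count}
t_N\sim\kappa_D\,N^{-5/2}x_D^{-N}\qquad(N\text{ even}),
\end{equation}
where $x_D>0$ tends to $x_c$. This is our only use of the signed expansion.

\subsection{Vertex splitting}
Put $H=\lfloor\sqrt D\rfloor$. A vertex is \emph{heavy} if its degree is at least
$H$, and \emph{light} otherwise. A \emph{cluster} is a connected component $K$ of
the set of heavy vertices. We write $\deg K$ for the sum of its degrees.

In the dual of $T$, a vertex of degree $d$ is a polygon with $d$ sides.
A \emph{chord system} in this polygon is a set of noncrossing chords, possibly
empty, such that no two endpoints lie on the same side and the tree of regions has
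diameter at most $2\log_2d$. A \emph{splitting} $s$ of $T$ is a choice of a chord
system at every heavy vertex; $|s|$ is its number of chords.

Draw the chords, placing each endpoint in the first half of its side in clockwise
order. The result is again a cubic map. In its dual triangulation each heavy vertex
has become a tree, whose edges are dual to the chords. Replace each of these edges
by a \emph{fan}: a $2$-gon containing a path of $H$ vertices, each joined to both
corners. We obtain a triangulation $U=U(T,s)$ with
\begin{equation}\label{size}
|T|\le|U|=|T|+(2H+2)|s|\le(3H+4)|T|.
\end{equation}
Let $\pi$ map each tree, with its fans, to the original vertex of $T$. Adjacent
vertices have equal or adjacent images, and every edge of $T$ has a lift. The
\emph{fibre} $\pi^{-1}(v)$ is connected and has diameter at most
$2\log_2\deg v+2$.

\begin{lemma}\label{exist}
For large $D$, every $T$ has a splitting with at most $13\deg v/D$ chords at each
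vertex $v$, for which all degrees of $U$ are at most $D$.
\end{lemma}
\proof
Let $L=\lfloor D/3\rfloor$, and start from the arc formed by all $d$ sides of a
polygon. If an arc has more than $L$ sides, cut it into two halves. Join the first
and last sides of each half by a chord, and continue with the arcs strictly inside
these chords. The depth of the recursion is at most $\log_2d$. The innermost chords
span disjoint arcs of at least $L/2$ sides, so there are at most $4d/L$ chords.
Every region meets at most $L+2$ sides and $3$ chords. A side carries at most one
endpoint coming from the polygon across it. So all degrees in $U$ are at most
$2(L+2)+3(H+2)\le D$.
\eop

By a fan of an arbitrary triangulation $U$ we mean a set of $H$ vertices whose
patch is the $2$-gon above. Such a set is a connected component of the set of
vertices of degree at most $4$, so distinct fans share no triangle. The pair
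$(T,s)$ is recovered from $U$ and the set $F$ of inserted fans. Call a set $F$ of
fans of $U$ \emph{admissible} if it arises in this way, and let $\phi(U)\ge1$ be
the number of admissible sets. We give $(T,s)$ the weight $x_D^{|T|}w(T,s)$, where
\[ w(T,s)=\frac{\eta^{|s|}}{\phi(U)}\,1\{\text{all degrees of $U$ are at most }D\},
\qquad\eta=x_D^{2H+2}. \]
By \eqref{size}, the preimages of a triangulation $U$ with degrees at most $D$ have
total weight exactly $x_D^{|U|}$.

\begin{lemma}\label{factor}
We have $w(T,s)=\prod_Kw_K$, a product over the clusters of $T$, where $w_K$ depends
only on $K$, the patch $P(B(K))$ and the restriction $s_K$ of $s$ to $K$.
Moreover $g(K)=\sum_{s_K}w_K$ satisfies $|\log g(K)|\le\alpha\deg K$, for some
$\alpha=O(D^{-1/2})$, $\alpha>0$.
\end{lemma}
\proof
The degree of a light vertex at most doubles. The degrees in the fibre of a heavy
vertex depend only on the chords in its cluster. So the indicator factorizes, and
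it remains to treat $\phi$.

Regard a fan as an edge between its corners. A set $F$ is admissible if and only if
the following three conditions hold.
\begin{itemize}
\item[(i)] Across the boundary edges of the fans of $F$ lie $2|F|$ distinct
triangles, none of which belongs to a fan of $F$.
\item[(ii)] $F$ is a forest.
\item[(iii)] Collapse the fans of $F$ to edges. For each tree of $F$, glue the dual
faces of its vertices along the duals of its edges. The triangles not listed in (i)
divide the contour of the resulting polygon into at least $H$ sides. The dual edges
form a chord system, and each endpoint comes first on its side.
\end{itemize}
These conditions are clearly necessary. When they hold, deleting the chords and
suppressing their endpoints gives a connected cubic map, and hence a pair $(T,s)$.
Group the fans of $U$ into classes, putting two fans in the same class if they have
equal or adjacent corners. Each condition can be checked within the classes
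separately, so $\phi(U)$ is a product over classes.

Now let $U=U(T,s)$. The corners of every fan of $U$ project to heavy vertices.
This is clear for inserted fans. Any other fan consists of $H$ unsplit light
vertices of $T$, all adjacent to the image of each corner. Thus every class lies
over a single cluster $K$. The fans over $K$, and conditions (i)--(iii) for them,
are determined by $P(B(K))$ and $s_K$. This proves the factorization. It also shows
that at most $|s_K|+\deg K/H$ fans lie over $K$.

A $d$-gon has at most $\binom d{2k}4^k$ systems of $k$ chords, so
$g(K)\le(1+2\sqrt\eta)^{\deg K}$. The splitting of Lemma~\ref{exist} gives
$g(K)\ge(\eta/2)^{13\deg K/D}\,2^{-\deg K/H}$. Both bounds have the required form.
\eop

\subsection{A nonnegative activity}
\begin{proposition}\label{P2}
For large $D$ there are an activity $z\ge0$, with $\|z\|\to0$ as $D\to\infty$, and a
measure $\nu$ on unrooted triples $(T,A,s)$, such that:
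\begin{itemize}
\item[(a)] the pair $(T,A)$ has the weight \eqref{weight} at $x=x_*$, and
$z(P(\{v\}))>0$ for every light vertex $v$;
\item[(b)] given $(T,A)$, the $s_K$ are independent, with laws $w_K/g(K)$;
\item[(c)] $U(T,s)$ has degrees at most $D$, and every such triangulation gets the
weight $x_D^{|U|}$;
\item[(d)] given $|T|=n$, we have $|U|=\lambda n+O_P(\sqrt n)$ for a constant
$\lambda\ge1$.
\end{itemize}
\end{proposition}
\proof
The degrees of $T$ sum to $3|T|$, so
\[ e^{3\alpha|T|}\sum_sw(T,s)=\prod_K(1+J_K)\prod_{v\text{ light}}(1+J_v), \]
where $J_K=e^{\alpha\deg K}g(K)-1\ge0$ and $J_v=e^{\alpha\deg v}-1>0$.
Expand the product. To a chosen family of clusters and light vertices, associate
the union $A$ of the corresponding sets $B(K)$ and $\{v\}$. For connected $X$, let
$z(P(X))$ be the sum of $\prod J$ over the families with union $X$. This depends
only on the patch, since the patch shows the degrees of all vertices of $X$. The
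terms with a given $A$ sum to $\prod_Xz(P(X))$, the product running over the
components of $A$.

A family with union $X\ni\rho$ is determined by the set $Y_0$ of the vertices of
its members, and $X\subset B(Y_0)$. Its term is at most
$\prod_{v\in Y_0}\eps e^{\theta\deg v}$, where $\eps\to0$ as $D\to\infty$. For heavy
vertices this holds because $H\to\infty$, and for light ones because $\alpha\to0$.
There is a connected set $Y\supset Y_0\cup\{\rho\}$ with $|Y|\le3|Y_0|$. By
\eqref{ball},
\[ \|z\|\le\sum_{k\ge1}2^k\eps^{k/3}C^k\longrightarrow0. \]

Define $\nu$ by \eqref{weight} at $x=x_De^{-3\alpha}$ and by (b). Then $(T,s)$ has
the weight $x_D^{|T|}w(T,s)$, which gives (c). By \eqref{count} and \eqref{size},
$\nu(|T|\ge n)$ is of order $n^{-5/2}$. So $x$ is the radius of convergence of $Z$,
that is, $x=x_*$.

Finally, replace $\eta$ by $\eta e^t$ for complex $|t|\le1$, keeping $\alpha$ fixed.
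The activity remains small and is analytic in $t$. By Proposition~\ref{P1},
$\E[e^{t|s|}\mid|T|=n]\le C|x_*(0)/x_*(t)|^n$ with $x_*(t)$ analytic. Taking
$t=\pm n^{-1/2}$ proves (d).
\eop

From now on $D$ is large and fixed, $z$ is this activity and $x=x_*$. Constants may
depend on $D$ unless they are called absolute. We attach independent uniform labels
to the corners of all triangles, and realize $s_K$ as a function of the labelled
patch $P(B(K))$. The labels are regarded as part of the fillings.

\section{Distances}\label{sec.dist}
\subsection{Slices}
We recall the slice decomposition~\cite{BG,Bou}. A \emph{slice} is a planar map
bounded by a \emph{base} edge and by two \emph{sides}, which join the ends of the
base to an apex and meet only there. The left side is a geodesic, and the right
side is the unique geodesic between its ends. The \emph{level} of a vertex is its
distance to the apex, up to an additive constant. The \emph{type} is the level of
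the left end of the base minus that of the right end.

A single edge is the only slice of type $-1$. It is also a slice of type $1$,
called \emph{empty}. Every other slice is obtained in a unique way as follows: glue
a sequence of slices along their sides, level by level, so that their bases form a
path, and close this path into a face by a new base. This is equation \eqref{RS},
where $R$ and $S$ count the types $1$ and $0$. The maps counted by $W_p^\bullet$ are
obtained in a unique way by gluing cyclically $p$ slices whose types sum to zero.
The level is then the distance to the distinguished vertex, up to a constant.
Let $V$ be one plus the number of empty slices in the full decomposition. For a
pointed map this is the number of vertices.

We fill all faces independently; vertices inside fillings have no level. Let $\mu$
be the law of a filled slice of type $0$ with base at level $0$. Its \emph{depth} is
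minus the level of its apex, and its \emph{width} is the largest absolute value of
a level. Let $\mu^\bullet$ be the law of a filled, rooted and pointed gasket
$(M,\rho,v_*)$, with $\rho$ at level $0$. It has partition function $2(R-1)+S^2$,
and it arises from two slices when the root edge is opened. A filled gasket is a
triple $(T,A,s)$.

Decompose a slice of type $0$ recursively, but leave its proper subslices of type
$0$ intact. These subslices are its \emph{children}, and the removed faces form its
\emph{cell}. A slice of type $1$, or a map of law $\mu^\bullet$, similarly consists
of an initial cell and slices of type $0$. The mean matrix of the two-type
decomposition is conjugate to the Jacobian in Proposition~\ref{P1}(c), and is
positive. So the slices of type $1$ alone form a subcritical process, and the mean
number of children under $\mu$ is $1$. Since $\|q\|<\infty$ and $b<b_1$, the total
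degree $\zeta$ of the faces of a cell has an exponential moment. Since
$\|q'\|<\infty$, the number of triangles of a filled cell is integrable.

The slices of type $0$, placed at the levels of their bases, thus form a critical
branching random walk; we call them \emph{particles}. Expected sums over the
particles of generation $j$ are expectations for $j$ steps of a random walk, whose
steps have exponential tails. This walk is symmetric, because reversing the
sequence of subslices of a face reflects the levels of the midpoints of their
bases. It has steps $\pm1$, because $q_3>0$.

The weights $q$ are admissible, $V$ has infinite mean, and \eqref{RS} converges
beyond $(R,S)$. In other words $q$ is regular critical, and $q_3>0$. For such
weights Addario-Berry and Albenque~\cite{AA} proved the following.
\begin{itemize}
\item[$(*)$] Given $V=n$, the space $(M,cn^{-1/4}d_M)$ with the uniform measure on
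its vertices converges in distribution to the Brownian sphere in the
Gromov--Hausdorff--Prokhorov topology, for a suitable $c>0$.
\end{itemize}

\begin{lemma}\label{brw}
We have $\mu(\mathrm{depth}\ge k)\ge ck^{-2}$. For slices of type $0$ or $1$, and
under $\mu^\bullet$, the following hold.
\begin{itemize}
\item[(a)] $\P(\mathrm{width}\ge k)\le Ck^{-2}$ and
$\E[V^{-1};\mathrm{width}\ge k]\le Ck^{-9/2}$.
\item[(b)] The number $\mathcal N$ of cells satisfies
$\P(\mathcal N\ge n)\sim cn^{-1/2}$. Let $F$ be the sum over the cells of a
nonnegative integrable function of the filled cell, of mean $f$. Outside an event
of probability $o(n^{-1/2})$, if $\max(F,\mathcal N)\ge n$, then
$F=(f+o(1))\mathcal N$ and each term is $o(\mathcal N)$.
\item[(c)] Call \emph{height} of a filling the largest distance from one of its
vertices to its boundary. A given cell has a filling of height at least $k$ with
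probability $O(k^{-9/2})$.
\end{itemize}
\end{lemma}
\proof
The number of particles of generation $k^2$ below level $-k$ has mean at least $c$
and second moment at most $Ck^2$. This gives the first claim.

(a) Let $u(k)=\mu(\mathrm{width}\ge k)$. The tree survives for $\eps k^2$
generations with probability $O(\eps^{-1}k^{-2})$. A cell with $\zeta>k$ in these
generations is exponentially unlikely. Stop each line of descent when it leaves
$(-k,k)$. By Kolmogorov's inequality, at most $C\eps$ particles are stopped in these
generations on average. Hence $u(4k)\le C_\eps k^{-2}+C\eps\,u(2k)$, and for small
$\eps$ this gives $u(k)=O(k^{-2})$. An initial cell does not affect the bound.

For the second bound it suffices that the event
$\{\mathrm{width}\ge k,\ V\le k^{5/2}\}$ have probability smaller than any power of
$k$. Outside events of such probability, $V\le k^{5/2}$ implies $\mathcal N\le k^3$.
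This in turn implies, by the sub-Gaussian bound on the height of a conditioned
Galton--Watson tree~\cite{ADJ}, that there are at most $k^{8/5}$ generations. In
these generations no level reaches $\pm k$, by Chernoff's bound.

(b) The first claim is classical. By the cycle lemma, given $\mathcal N$ the cells
are a cyclic shift of a bridge. By the local limit theorem, each half of the bridge
has bounded density with respect to independent cells. So the law of large numbers
holds on $\{\mathcal N\ge\eps n\}$. By Wald's identity,
$\P(F\ge n,\mathcal N<\eps n)\le Cn^{-1}\E\min(\mathcal N,\eps n)
\le C\sqrt{\eps/n}$.

(c) Consider the maps counted by $W_p$ that have diameter at least $k$. Their weight
is at most $Cb_1^pk^{-9/2}$. For $p\ge k/4$ this follows from $W_p\le b^p$. For
$p<k/4$, point the map and divide by $V$. One of its $p$ slices has width at least
$k/8$, and we apply (a) together with $W_p^\bullet\le b^p$.

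A filling of height at least $k$ contains, for some $j\ge0$, a patch or a gasket of
diameter at least $ck/(j+1)^2$ nested inside $j$ gaskets. Each level of nesting
applies the operator $\Phi_W\bC$, whose norm is at most $1/2$. Large patches have
exponentially small weight. So the weights of these fillings form a sequence of
norm at most $C\sum_j2^{-j}(j+1)^9k^{-9/2}$. Finally, a cell has on average at most
$Cq_pb^p$ faces of degree $p$.
\eop

The next lemma provides the stationarity needed for subadditivity. For $a\le0$, an
\emph{$a$-slice} is a particle at level $a$ that has no ancestor at level $a$. Given
the cells outside them, the $a$-slices are independent translates of $\mu$. A cell
outside the $a$-slices is \emph{$k$-stray} if it has a vertex at level at most
$a-k$. Removing the cells outside the $a$-slices leaves a sequence of $a$-slices and
of single edges of these cells. Hence, in the absence of $k$-stray cells,
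consecutive $a$-slices of depth at least $k$ are glued directly to one another at
the levels $\le a-k$.

\begin{lemma}\label{stray}
(a) Take an infinite sequence of independent slices of law $\mu$, and fix $B\ge1$.
The probability that a $k$-stray cell precedes, in depth-first order, the first
$a$-slice of depth at least $Bk$ tends to $0$ as $k\to\infty$, uniformly in $a\le0$.

(b) Under $\mu^\bullet$, uniformly in $a\le-k$, the mean number of $a$-slices is
bounded, and a $k$-stray cell exists with probability $o(k^{-2})$.
\end{lemma}
\proof
Let $v_j(k)$ be the probability that a particle at level $a-j$, $j\ge1$, with no
ancestor at level $a$, has a $k$-stray cell in its slice. By Lemma~\ref{brw},
$v_j(k)\le Ck^{-2}$ for $j\le k/2$. For fixed $j$, stop the lines of descent when
they hit $a$ or leave $(a-k/3,a+k/3)$. By recurrence of the walk, the mean number of
particles stopped in the second way is $o(1)$. The mean number of particles before
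stopping is $O(k^2)$, so cells with $\zeta>k/3$ are negligible. Thus
$v_j(k)=o(k^{-2})$.

For (a), explore the cells in depth-first order up to the first one that reaches
level $a-Bk$. On the event in question a stray cell is explored. Let $n_i$ be the
mean number of explored particles at level $a+i$, $i\ge1$, whose ancestors are all
above $a$. Those with no ancestor at level $a+i$ start independent slices, each of
which ends the exploration with probability at least $c(Bk+i)^{-2}$. Each of them
contributes at most $Ci$ to $n_i$ on average, by the standard bound on the Green
function of the walk killed on leaving $(a,\infty)$. So $n_i\le Ci(Bk+i)^2$.
A stray cell either belongs to one of the particles counted by the $n_i$, or
descends from one of their children below $a$. Its probability is at most
\[ C\sum_{i\ge1}n_ie^{-ci}\Big(e^{-ck}+\sum_{j\ge1}e^{-cj}v_j(k)\Big)
=o(k^{-2})\sum_{i\ge1}n_ie^{-ci}=o(1). \]
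For (b), explore the whole tree; now $n_i\le Ci$. The mean number of $a$-slices
descending from one particle is a hitting probability, so it is at most $1$.
\eop

\subsection{The half-plane}
We need a version of $d_U$ that is defined on a part of $T$. Let $\mathcal S$ be
$T$, or a union of filled slices glued along parts of their sides. A vertex is
\emph{inner} if it is not on the boundary of $\mathcal S$. It is \emph{visible} if
it is inner and light, or if it belongs to a component of inner heavy vertices whose
neighbours are all inner. By Lemma~\ref{factor}, $\mathcal S$ determines the fibres
of the visible vertices and the adjacencies between them.

Fix $\Lambda\ge1$. Give the edges of $\mathcal S$ length $\Lambda$. Add the visible
fibres, with edges of length $1$ for the adjacencies of $U$ within and between them.
Join each visible vertex to all vertices of its fibre by edges of length $\Lambda$.
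Let $d_\Lambda$ be the resulting distance on the vertices of $\mathcal S$. Then
$d_{\mathcal S}\le d_\Lambda\le\Lambda d_{\mathcal S}$. Further gluing preserves
visibility, so it can only decrease $d_\Lambda$.

Let $(\sigma_i)_{i\in\mathbb Z}$ be independent with law $\mu$, and let
$1\le k\le t\le m$. Take the indices from the last $i\le0$ to the first $i\ge1$ for
which $\sigma_i$ has depth at least $m$. Among these, keep the slices of depth at
least $k$, and glue them in order at the levels $\le-k$ only. Call the result
$\cW(k,m)$. Between two consecutive slices, a descending path separates all slices
on the left from all slices on the right. We call it an \emph{interface}; it starts
at a \emph{top point}, at level $-k$. Let $\gamma$ be the interface between the
indices $\le0$ and $\ge1$, and let $\gamma_j$ be its vertex at level $-j$. In
$\cW(k,m)$ put
\[ \sX(k,t,m)=d_\Lambda(\gamma_k,\gamma_t),\qquad
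\sY(k,t,m)=d_\Lambda(\gamma_k,\{\text{levels}\le-t\}), \]
so that $\sY\le\sX\le\Lambda(t-k)$.

\begin{proposition}\label{P3}
There is $\chi_\Lambda\in[0,\Lambda]$ such that $\sX/(t-k)$ and $\sY/(t-k)$ tend to
$\chi_\Lambda$ in probability, whenever $k\to\infty$ and $t/k$, $m/t$ converge to
limits in $(1,\infty)$.
\end{proposition}
\proof
Define, with $B$ ranging over the integers $\ge2$,
\[ \chi=\chi_\Lambda=\inf_B\ \liminf_{j\to\infty}\
\frac{\Lambda j+\E\sX(j,Bj,B^2j)}{Bj}. \]
We apply Lemma~\ref{stray}(a) on both sides of $\gamma$, using the mirror order on
the left.

\emph{Upper bound.} We show that $\sX\le(\chi+o_P(1))(t-k)$ whenever $t-k$ and $m-t$
tend to infinity. Fix $\eps>0$. Choose $B$, and an arbitrarily large $j$, for which
the ratio above is at most $\chi+\eps$. Put $a_i=-k-iBj$ for
$0\le i<\lfloor(t-k)/(Bj)\rfloor$. The $a_i$-slices on the two sides of $\gamma$ form
a copy of the sequence $(\sigma_n)$. Let $\sX_i$ be the variable $\sX(j,Bj,B^2j)$ of
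this copy. Let $E_i$ be the event that on both sides no $j$-stray cell precedes the
first $a_i$-slice of depth at least $B^2j$. Then $\P(E_i^c)\le\eps_j$, where
$\eps_j\to0$.

On $E_i$ the copy of $\cW(j,B^2j)$ is glued into $\cW(k,m)$, with its central
interface on $\gamma$. So the distance between the vertices of $\gamma$ at levels
$a_i$ and $a_i-Bj$ is at most $\Lambda j+\sX_i+\Lambda Bj\,1_{E_i^c}$.

Let $i'>i$. Suppose that $E_i$ holds and that the slices defining $\sX_i$ do not
reach level $a_{i'}$. This event, and the value of $\sX_i$ on it, are determined by
the cells outside the $a_{i'}$-slices. Those cells are independent of $\sX_{i'}$.
Hence the covariance of $\sX_i/(Bj)$ and $\sX_{i'}/(Bj)$ is at most
$2\Lambda^2\eps_j+o(1)$ as $i'-i\to\infty$. The inequalities of Chebyshev and Markov
give $\limsup\P(\sX>(\chi+3\eps)(t-k))\le C_{\eps,\Lambda}\,\eps_j$. Now let
$j\to\infty$.

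\emph{Lower bound for $\sX$.} For large $B$ and $j=\lceil t/B\rceil$ we have
\[ \sX(j,Bj,B^2j)\le\sX(j,k,m)+\sX(k,t,m)+\Lambda B. \]
Take expectations, using the definition of $\chi$ on the left and the upper bound
for $\sX(j,k,m)$. We get $\E\sX(k,t,m)\ge\chi(t-k)-\Lambda t/B-o(k)$, with $B$
arbitrary. Together with the upper bound, this proves the claim for $\sX$.

\emph{Lower bound for $\sY$.} Fix a small $\eps$, and put
$j=\lfloor\eps k\rfloor$ and $a=j-t<-k$. Call an $a$-slice \emph{deep} if its depth
is at least $j$. Take $n=Bk$, with $B$ so large that with probability at least
$1-\eps$ no slice of $\cW(k,m)$ reaches level $-n$. We work on this event.

W.h.p.\ on both sides no $j$-stray cell precedes the first $a$-slice that reaches
level $-2n$. The number of deep $a$-slices before it is geometric, with bounded
mean. The deep $a$-slices are independent and identically distributed, so the upper
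bound applies simultaneously to the interfaces next to all those lying in
$\cW(k,m)$. These interfaces start at level $-t$ and pass through $\gamma_n$. Their
top points are therefore within distance $\chi(n-t)+o_P(k)$ of $\gamma_n$ in
$\cW(k,2n)$.

Take a path realizing $\sY$. Every face incident to a level $\le-t$ belongs to a
deep $a$-slice. So the path meets such a slice, and it first does so on a side, at a
level between $-t$ and $a$. From there a top point is at most $j$ edges away. Hence
\[ \sX(k,n,2n)\le\sY+\Lambda(j+1)+\chi(n-t)+o_P(k). \]
The left side is $\chi(n-k)+o_P(k)$, and $\eps$ is arbitrary.
\eop

\subsection{The sphere}
\begin{proposition}\label{P4}
There is $\chi\in(0,\infty)$ such that, under
$\mu^\bullet(\,\cdot\mid h^4\le V\le2h^4)$, the Gromov--Hausdorff distance between
$(U,d_U)$ and $(M,\chi d_M)$ is $o_P(h)$ as $h\to\infty$.
\end{proposition}
\proof
By Lemma~\ref{brw}(b) the conditioning event has probability of order $h^{-2}$, and
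$|T|=O_P(h^4)$.

\emph{Step 1: rough bounds.} W.h.p.\ every linked set of $(T,A)$ satisfies
\begin{equation}\label{animal}
m(X)\le C(|X|+\log h),
\end{equation}
with $C$ absolute. Indeed, add a vertex of a gasket to $X$ and move the root there.
This costs a fixed power of $h$, and Lemma~\ref{peel} applies. An excursion of a
path out of $M$ can be replaced by a part of the contour of a face, and a vertex of
$T$ can be replaced by a path in its fibre. So, for $H\ge2C$, \eqref{animal} gives
\begin{equation}\label{rough}
\begin{gathered}
d_M\le C'(d_T+\log h)\ \text{ on }M,\qquad
d_U(u,v)\le C'(d_T(\pi u,\pi v)+\log h),\\
|K|\le\log h\ \text{ for every cluster }K.
\end{gathered}
\end{equation}

\emph{Step 2: one layer.} Fix $\Lambda$, and constants
$0<\eps\ll\beta\ll\vartheta\ll1$. Put $k=\lfloor\eps h\rfloor$,
$t=\lfloor\beta h\rfloor$ and $\ell=d_M(\rho,v_*)$. Consider the multiples $a$ of
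$t$ with $\vartheta h\le-a\le\ell-\vartheta h$; their number is $O_P(1)$. By
Lemma~\ref{stray}(b), w.h.p.\ there is no $k$-stray cell for any of them. Call an
$a$-slice deep if its depth is at least $k$. The number $r$ of deep $a$-slices has
unconditional mean $O(h^{-2})$, so it is $O_P(1)$ under the conditioning.

Repeat these $r$ slices periodically, and glue them at the levels $\le a-k$ only.
Let $o$ be a top point of this strip. Suppose that the ball of graph radius
$3\Lambda t$ around $o$ meets two slices whose indices differ by at least $r$. Then
it meets $r$ consecutive interfaces, at levels $a+O(\Lambda t)$ by \eqref{rough}.
Going up the two extreme interfaces and over one more base, we find a path of length
$O(\Lambda t)$ from a top point to its translate by one period. Its image in $T$
winds once around the annulus between $\rho$ and $v_*$, or passes through one of
them. So its vertices in $M$ separate $\rho$ from $v_*$. They form a set of
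$d_M$-diameter $O(\Lambda\beta h)$, at distance at least $\vartheta h/2$ from both
points. The Brownian sphere has no cut point, and a path in it can be approximated
by paths in $M$. By $(*)$, the probability that such a set exists tends to $0$ as
$h\to\infty$ and then $\beta\to0$. We discard this event.

The ball around each $o$ thus lies in a block of at most $r$ consecutive slices, and
avoids the two outer sides of the block. Define $\sX_o$ and $\sY_o$ in this block as
above, starting from $o$ and with target level $a-t$. Since clusters have at most
$\log h$ vertices, these values do not change when further slices are glued to the
outer sides.

Under $\mu^\bullet$, given $r$, the slices of a fixed block are independent with law
$\mu(\,\cdot\mid\mathrm{depth}\ge k)$. A block of bounded length is contained in
$\cW(k,m)$ with probability close to $1$ if $m/k$ is large. We may therefore apply
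Proposition~\ref{P3} to each of the boundedly many choices of $a$, $r$, $o$ and the
block. Since $\mu^\bullet(r\ge1)=O(h^{-2})$, each choice fails with probability
$o(h^{-2})$. So w.h.p., for all $a$ and $o$,
\begin{equation}\label{layer}
\sX_o,\ \sY_o=\chi_\Lambda t+O(\Lambda\eps h).
\end{equation}

\emph{Step 3: adding the layers.} The geodesic from $\rho$ to $v_*$ along which the
cyclic gluing is closed is an interface for every $a$. Summing the corresponding
$\sX_o$ gives the upper bound in
\begin{equation}\label{twopoint}
d_\Lambda(\rho,v_*)=\chi_\Lambda\ell+O(\Lambda\vartheta h+\Lambda\ell\eps/\beta).
\end{equation}
For the lower bound take an optimal path from $\rho$ to $v_*$, and follow its
projection to $T$. Let $\Sigma_a$ be the set of vertices at levels $\ge a-k$ on the
sides of the deep $a$-slices. It separates the rest of these slices, which contains
$v_*$, from the outside. Let $w_a$ be the last vertex of the path within
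$d_T$-distance $2\log h$ of $\Sigma_a$. Consider the portion of the path from $w_a$
to the next vertex of level $\le a-t$. It lifts to the periodic strip, and starts
within $k+2\log h$ edges of a top point $o$. If its length is below $\Lambda t$, it
stays in the ball around $o$, and all its vertices are visible there by
\eqref{rough}. So in all cases its length is at least
$\chi_\Lambda t-O(\Lambda\eps h)$, by \eqref{layer}.

These portions do not overlap. Indeed, every deep $(a-t)$-slice lies inside an
$a$-slice and is disjoint from $\Sigma_a$. By \eqref{rough}, the distance between
$\Sigma_a$ and $\Sigma_{a-t}$ is much larger than $\log h$. So $w_a$ is outside the
deep $(a-t)$-slices. The path must visit $\Sigma_{a-t}$ after $w_a$, and hence
reaches a level $\le a-t$ before $w_{a-t}$. This proves \eqref{twopoint}.

\emph{Step 4: conclusion.} Letting $\eps,\beta,\vartheta\to0$ in this order, we get
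$d_\Lambda(\rho,v_*)=\chi_\Lambda d_M(\rho,v_*)+o_P(h)$. Given the filled gasket,
$v_*$ is uniform, and $\rho$ is independent of it with law at least a constant times
the uniform law, w.h.p. So the estimate holds for all but a fraction $o_P(1)$ of the
pairs of vertices of $M$. The limit measure in $(*)$ has full support, and
$d_\Lambda\le\Lambda d_M$. Hence the estimate holds uniformly for all pairs.

Let $u,v\in M$, and write $d_U(u,v)$ for the distance between their fibres. Clearly
$d_\Lambda\le d_U+2\Lambda$. Conversely, an optimal path for $d_\Lambda$ uses at
most $1+d_\Lambda/\Lambda$ vertices of $T$ itself. Replace each such vertex $w$ by a
path in its fibre, of length at most $2\log_2\deg w+2\le4\sqrt{\deg w}$. By
Cauchy--Schwarz and \eqref{animal},
$d_U\le(1+C\Lambda^{-1/2})d_\Lambda+o_P(h)$. It follows that
$\chi_{\Lambda'}\le(1+C\Lambda^{-1/2})\chi_\Lambda$ for all $\Lambda,\Lambda'$. So
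$\chi_\Lambda$ has a finite limit $\chi$, which is positive by \eqref{rough}, and
$d_U=\chi d_M+o_P(h)$ uniformly on $M$.

Finally, there are $O_P(h^4)$ cells, so by Lemma~\ref{brw}(c) all fillings have
height $o_P(h)$. By \eqref{rough}, the fibres have diameter $o_P(h)$, and every
vertex of $U$ is within $o_P(h)$ of a fibre over $M$.
\eop

\section{Proof of Theorem~\ref{T1}}\label{sec.proof}
\emph{Three changes of measure remain. We first fix the size of $T$ under
$\mu^\bullet$, then remove the bias caused by the distinguished gasket, and finally
pass from the size of $T$ to the size of $U$.}

\medskip
Let $P_0$ be the patch of a vertex of degree $6$ that carries a loop, with two
triangles and a hole of length $1$ on each side of the loop. By
Proposition~\ref{P2}(a), $z(P_0)>0$. A \emph{slot} of a gasket is a face whose
filling starts with $P_0$. Its \emph{content} is what fills the other hole of $P_0$,
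together with the chords at the vertices there. A content with $i$ triangles and $j$
chords has \emph{size} $i+(2H+2)j$. The central vertex of $P_0$ is light, so no
cluster crosses it. Hence the contents of the slots are independent and identically
distributed, given everything else. Their size is odd, and takes the values $1$ and
$3$ with positive probability. It has infinite variance, by
Proposition~\ref{P1}(b) applied to $W_1'$.

\begin{lemma}\label{exact}
Under $Q_n=\mu^\bullet(\,\cdot\mid|T|=n)$, the space $(U,cn^{-1/4}d_U)$ converges to
the Brownian sphere for a suitable $c>0$. The numbers of vertices, of edges, and of
slots with content of size $1$ in $M$, divided by $n$, converge in probability to
positive constants. The largest filling has $o_P(n)$ triangles.
\end{lemma}
\proof
Condition first on $n\le|T|\le(1+\eps')n$. By Lemma~\ref{brw}(b) this is
asymptotically the same as conditioning $V$ to lie in a proportional interval. The
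assertions then follow from $(*)$, Proposition~\ref{P4} and Lemma~\ref{brw}(b), with
errors that vanish as $\eps'\to0$. It remains to compare $Q_n$ with $Q_{n'}$ for
$n'$ in this interval.

Let $G=\lfloor\eps\sqrt n\rfloor$. Choose a particle of generation $G$ and remove its
slice; call the remainder $\tau$. The total $\mu^\bullet$-weight of such remainders
is the mean number $\lambda_0$ of children of the initial cell. Their normalized law
$\hat\P$ is that of a spine of $G$ independent size-biased cells, with independent
slices attached to it. By Proposition~\ref{P1}, $s_m=\mu(m\text{ triangles})$ and
$s_n^\bullet=\mu^\bullet(|T|=n)$ are asymptotic to constants times $m^{-3/2}$ and
$n^{-3/2}$, for $m$ odd and $n$ even. Comparing tails in Lemma~\ref{brw}(b) shows
that $s_n^\bullet\sim\lambda_0s_{n-1}$.

Under $Q_n$, a given $\tau$ with $|\tau|<n/2$ occurs with probability
$\lambda_0\hat\P(\tau)s_{n-|\tau|}/s_n^\bullet$, and these events are disjoint.
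Apart from its first term, $|\tau|$ is under $\hat\P$ a sum of $G-1$ independent
identically distributed variables, of span $2$ and with tail asymptotic to
$cm^{-1/2}$. So $|\tau|=O_P(\eps^2n)$. Up to an error in total variation that
vanishes with $\eps$, we may therefore sample $Q_n$ by drawing $\tau$ from $\hat\P$
and inserting a slice with $n-|\tau|$ triangles. By Gnedenko's local limit theorem,
an even shift much smaller than $G^2$ changes the law of $|\tau|$ little in total
variation. So for $\eps'\ll\eps^2$ we can couple $Q_n$ and $Q_{n'}$ in such a way
that the inserted slices coincide with probability close to $1$.

Under $\hat\P$ all levels of $\tau$ are within $\omega=O_P(\sqrt G)$ of the base of
the inserted slice, by Lemma~\ref{brw}(a). The fillings of $\tau$ have height
$o_P(\sqrt G)$ by Lemma~\ref{brw}(c), combined with Cauchy--Schwarz for the
size-biased cells. Following descending paths, we see that all of $\tau$ is within
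distance $O_P(\sqrt G)$ of that base. Beyond depth $\omega$, the two sides of the
inserted slice are glued to each other. The bounds \eqref{rough} hold under $Q_n$
with $h=n^{1/4}$, by the same proof. So the two coupled graphs $U$ become identical
when a set of diameter $O_P(\sqrt\eps\,n^{1/4})$ is contracted in each. The counts
in the statement differ by $O_P(\eps^2n)$. Let $\eps\to0$.
\eop

\begin{lemma}\label{unbias}
Let $\nu_n=\nu(\,\cdot\mid|T|=n)$. The total variation distance between the laws of
$(T,A,s)$ under $\nu_n$ and under $Q_n$ tends to $0$.
\end{lemma}
\proof
The density of $Q_n$ with respect to $\nu_n$ is proportional to the bounded variable
$\Theta=n^{-2}\sum_MV(M)E(M)$, where the sum is over all gaskets and $E$ counts
edges. By Lemma~\ref{exact}, $\Theta$ converges under $Q_n$ to a positive constant.
It suffices to show that $\Theta$ is bounded away from $0$ in $\nu_n$-probability.
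It then converges to the same constant under $\nu_n$, and the density tends to $1$.

The coefficient $x_*^{n-1}[x^{n-1}]Z'$ is of order $n^{-3/2}$, and counts pairs with
a root and a marked triangle. Expand it by \eqref{chain}. Each factor $\bC_{pk}$
counts a gasket lying between the two marks, with two distinguished faces and all
other faces filled. In the $j$-th term, one of the $2j+3$ factors has at least
$(n-1)/(2j+3)$ triangles. By \eqref{coef}, this term is
$O((j+1)^{5/2}2^{-j}n^{-3/2})$. Again by \eqref{coef}, we lose an arbitrarily small
proportion of the total by assuming that $j$ is bounded, and that the large factor is
some $\bC_{pk}$ with $p,k$ bounded.

By \eqref{cyl}, $\bC_{pk}$ is a polynomial in $R,S$ with nonnegative coefficients.
So the filled faces of this gasket are distributed as those of at most $p+k$ slices.
By Euler's formula, its number of vertices differs by $O(p+k)$ from the sum of the
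values of $V$ for these slices. One of the slices has at least $cn$ triangles. Each
type of slice occurs in $\mu^\bullet$ with a fixed partner. So Lemma~\ref{exact}
shows that this slice has $V\ge c'n$, except for a total weight $o(n^{-3/2})$.
Then $\Theta\ge c''$.
\eop

\noindent{\bf End of the proof.}
By Proposition~\ref{P2}(c), the law of $U$ under $\nu(\,\cdot\mid|U|=N)$ is that of
$U_N$. By \eqref{count} and Proposition~\ref{P1}, $\nu(|U|=N)$ and $\nu(|T|=n)$ are
asymptotic to constants times $N^{-7/2}$ and $n^{-7/2}$. By Proposition~\ref{P2}(d)
and \eqref{size}, $\nu(|U|\ge N)\sim\nu(\lambda|T|\ge N)$, which relates the two
constants.

Fix a large $B$, and let $I=[N,N+B\sqrt N]$. The events $\{|U|\in I\}$ and
$\{\lambda|T|\in I\}$ have asymptotically equal mass. By Proposition~\ref{P2}(d), the
second is contained in the first up to a proportion that vanishes as $B\to\infty$.
Hence, up to an error that vanishes as $B\to\infty$, the conclusions of
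Lemma~\ref{exact} hold under $\nu(\,\cdot\mid|U|\in I)$, with $n=N/\lambda$ and with
$M$ the unique largest gasket.

Fix a large $m_0$, and erase the contents of size at most $m_0$ from the slots of
this gasket. Call what remains the \emph{core}. It determines $U$ up to
Gromov--Hausdorff distance $O(m_0)$. A core is \emph{good} if the number $r$ of
erased contents lies in $[c_0N,2N]$. By Lemma~\ref{exact} we can choose $c_0$,
independent of $m_0$ and $B$, such that the core is good with probability close to
$1$ given $|U|\in I$.

Given a good core, $|U|$ is a constant plus a sum of $r$ independent identically
distributed bounded variables of span $2$. Their variance $\sigma^2$ tends to
infinity with $m_0$. Let $e$ be the conditional mean of $|U|$, and let $f(N')$ be the
conditional probability that $|U|=N'$. The nonuniform local limit
theorem~\cite[Ch.~VII]{Pe} states that, uniformly in even $N'$,
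\[ f(N')=\frac2{\sigma\sqrt r}\Big(\frac{e^{-y^2/2}}{\sqrt{2\pi}}
+\frac{o(1)}{1+y^2}\Big),\qquad y=\frac{N'-e}{\sigma\sqrt r}. \]
So for $N'\in I$ and $\sigma\gg B$,
\[ |f(N')-f(N)|\le
\frac{CB/\sigma+o(1)}{\sigma\sqrt N\,\big(1+(N-e)^2/(\sigma^2N)\big)}, \]
with $C$ independent of $m_0$ and $B$.

The good cores for which $e$ lies in a given interval of length $\sigma\sqrt N$ have
$\nu$-mass at most $C\sigma\sqrt N\,N^{-7/2}$. Indeed, by Chebyshev's inequality at
least half of this mass has $|U|$ within $C\sigma\sqrt N$ of the interval, and
$|U|\ge c_0N$ always. Summing over these intervals, we obtain
\[ \sum_{\text{good cores}}\nu(\text{core})\,|f(N')-f(N)|
\le(CB/\sigma+o(1))\,N^{-7/2}. \]
Now average over the even $N'\in I$. The laws of the core given $|U|=N$ and given
$|U|\in I$ differ on good cores by at most $CB/\sigma+o(1)$ in total variation. The
second law gives good cores a mass close to $1$, and therefore so does the first.
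Letting $N$, then $m_0$, and then $B$ tend to infinity proves Theorem~\ref{T1}.
\eop

\begin{thebibliography}{99}
\bibitem{AA} L.~Addario-Berry, M.~Albenque, Convergence of non-bipartite maps via
symmetrization of labeled trees, \emph{Ann. H. Lebesgue} 4 (2021);
arXiv:1904.04786.
\bibitem{ADJ} L.~Addario-Berry, L.~Devroye, S.~Janson, Sub-Gaussian tail bounds for
the width and height of conditioned Galton--Watson trees, \emph{Ann. Probab.} 41
(2013).
\bibitem{AFL} M.~Albenque, \'E.~Fusy, T.~Leh\'ericy, Random cubic planar graphs
converge to the Brownian sphere, \emph{Electron. J. Probab.} 28 (2023).
\bibitem{Be} O.~Bernardi, On triangulations with high vertex degree,
arXiv:math/0601678.
\bibitem{BCM} O.~Bernardi, N.~Curien, G.~Miermont, A Boltzmann approach to
percolation on random triangulations, \emph{Canad. J. Math.} 71 (2019).
\bibitem{BF} O.~Bernardi, \'E.~Fusy, Bijections for planar maps with boundaries,
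arXiv:1510.05194.
\bibitem{Bo} G.~Borot, Formal multidimensional integrals, stuffed maps, and
topological recursion, \emph{Ann. Inst. H. Poincar\'e D} 1 (2014).
\bibitem{Bou} J.~Bouttier, \emph{Planar maps and random partitions}, habilitation
thesis, 2019, Chapter~2.
\bibitem{BG} J.~Bouttier, E.~Guitter, Planar maps and continued fractions,
\emph{Comm. Math. Phys.} 309 (2012); arXiv:1007.0419.
\bibitem{Bu} T.~Budd, The peeling process of infinite Boltzmann planar maps,
\emph{Electron. J. Combin.} 23 (2016).
\bibitem{CLG} N.~Curien, J.-F.~Le Gall, First-passage percolation and local
modifications of distances in random triangulations, arXiv:1511.04264.
\bibitem{Ey} B.~Eynard, \emph{Counting Surfaces}, Birkh\"auser, 2016, Chapter~3.
\bibitem{FS} P.~Flajolet, R.~Sedgewick, \emph{Analytic Combinatorics}, Cambridge
University Press, 2009, Chapter~VI.
\bibitem{KSW} V.~Kazakov, M.~Staudacher, T.~Wynter, Exact solution of discrete
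two-dimensional $R^2$ gravity, \emph{Nuclear Phys. B} 471 (1996).
\bibitem{Ko} G.~Korchemsky, Matrix model perturbed by higher order curvature terms,
\emph{Modern Phys. Lett. A} 7 (1992).
\bibitem{K03} M.~Krikun, Uniform infinite planar triangulation and related
time-reversed critical branching process, \emph{J. Math. Sci.} 131 (2005).
\bibitem{K07} M.~Krikun, Explicit enumeration of triangulations with multiple
boundaries, arXiv:0706.0681.
\bibitem{LG} J.-F.~Le Gall, Uniqueness and universality of the Brownian map,
\emph{Ann. Probab.} 41 (2013).
\bibitem{LGP} J.-F.~Le Gall, F.~Paulin, Scaling limits of bipartite planar maps are
homeomorphic to the 2-sphere, \emph{Geom. Funct. Anal.} 18 (2008).
\bibitem{Le} T.~Leh\'ericy, First-passage percolation in random planar maps and
Tutte's bijection, arXiv:1906.10079.
\bibitem{Mi} G.~Miermont, The Brownian map is the scaling limit of uniform random
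plane quadrangulations, \emph{Acta Math.} 210 (2013).
\bibitem{Pe} V.~Petrov, \emph{Sums of Independent Random Variables}, Springer, 1975.
\bibitem{Th} W.~Thurston, Shapes of polyhedra and triangulations of the sphere,
\emph{Geom. Topol. Monogr.} 1 (1998).
\end{thebibliography}
\end{document}
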